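\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sv}{\mathsf v}
\newcommand{\bb}{\mathsf b}
\newcommand{\sD}{\mathsf D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\rc}{\mathrm c}
\newcommand{\rr}{\mathrm r}
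\newcommand{\ii}{\mathrm i}
\newcommand{\Yn}{Y_{\mathrm{new}}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{center}
\Large\bf Mobility edge and fractal singular vectors at the lower edge\\ of heavy-tailed rectangular random matrices
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.85\textwidth}
Let $X$ be an $N\times n$ matrix with iid symmetric entries having a bounded density and a power tail of index $\alpha\in(0,2)$, and let $N/n\to\sa>1$. Bao, Lee and Xu showed that, for $\gamma<1$, the right singular vectors of the $n^\gamma$ smallest singular values have localization length $O(n/\log n)$. We find the true exponent. There is an explicit $s_*=s_*(\alpha,\sa)\in(\alpha,2)$ such that, for every $\gamma\in(1/2,1)$, almost all of these vectors have localization length $n^{o(1)}$ if $\gamma s_*\le1$, and $n^{(\gamma s_*-1)/(s_*-1)+o(1)}$ if $\gamma s_*>1$. Thus whenever $s_*>1$, and in particular for all $\alpha\in[1,2)$, there is an Anderson transition at the index $n^{1/s_*}$. It is followed by a phase of extended but non-ergodic singular vectors.
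\end{minipage}
\end{center}

\section{Introduction}

How many coordinates carry an eigenvector of a large random matrix? When the entries have heavy tails, the answer can depend on the position of the eigenvalue. One then wants to find the point of the spectrum at which localization ends, called the mobility edge, and to describe the eigenvectors beyond it.

We study this problem at the lower spectral edge of a tall matrix with iid entries of tail index $\alpha$. Bao, Lee and Xu \cite{BLX} discovered that the right singular vectors at this edge change their nature at $\alpha=2$. For $\alpha>2$ they are incompressible. For $\alpha<2$ and any $\gamma<1$, each of the lowest $n^\gamma$ of them has most of its mass on $O(n/\log n)$ coordinates. How far this bound is from the truth was left open.

We determine the exponent of the localization length for almost all of these vectors, for every $\alpha\in(0,2)$, every aspect ratio and every $\gamma\in(1/2,1)$. The regime called localized in \cite{BLX} turns out to contain two phases. In the first, a vector lives on $n^{o(1)}$ coordinates. In the second, it is spread over $n^{\sD+o(1)}$ coordinates, where $\sD$ grows linearly in $\gamma$ from $0$ to $1$.

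\subsection{Results}

\begin{definition}[The matrix]\label{def:model}
Let $\alpha\in(0,2)$. Let $\xi$ be a symmetric random variable with a bounded density which is asymptotic to $\frac\alpha2|t|^{-1-\alpha}$ as $|t|\to\infty$. Let $X$ be an $N\times n$ matrix whose entries are independent copies of $n^{-1/\alpha}\xi$, where $N/n\to\sa\in(1,\infty)$. We write $\lambda_1\le\dots\le\lambda_n$ for the eigenvalues of $X^TX$ and $u_1,\dots,u_n$ for corresponding orthonormal eigenvectors.
\end{definition}

After rescaling, this covers the symmetric stable, Student and Pareto laws of infinite variance.

\begin{definition}[The critical exponent]\label{def:exp}
Put $\beta=\alpha/2$. Define $\sv>0$ and $\mathsf I_1,\mathsf I_2$ by
\[
\int_0^\infty e^{-t-\sv t^\beta}dt=1-\frac1\sa,\qquad \mathsf I_k=\int_0^\infty t^{k\beta-1}e^{-t-\sv t^\beta}dt .
\]
Integration by parts gives $\sa\beta\sv\mathsf I_1=1$ and $\sv\mathsf I_2<\mathsf I_1$. Hence the decreasing function
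\[
\Lambda(q)=\frac{\sv\mathsf I_2}{\mathsf I_1}\left(\frac{\Gamma(1+\beta)\,\Gamma(q-\beta)}{\Gamma(1-\beta)\,\Gamma(q+\beta)}\right)^2,\qquad q>\beta,
\]
equals $1$ at a unique point $q_*\in(\beta,1)$. Set $s_*=2q_*$ and, for $\gamma<1$,
\[
\sD(\gamma)=0\quad\text{if }\gamma s_*\le1,\qquad\qquad \sD(\gamma)=\frac{\gamma s_*-1}{s_*-1}\quad\text{if }\gamma s_*>1 .
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $\gamma\in(1/2,1)$ and $\kappa>0$. There is $c>0$ such that, for large $n$ and with probability at least $1-n^{-c}$, all but at most $n^{\gamma-c}$ of the indices $k\le n^\gamma$ satisfy
\[
\sum_{j=1}^n u_k(j)^2\,\one\big\{n^{-\sD(\gamma)-\kappa}\le u_k(j)^2\le n^{-\sD(\gamma)+\kappa}\big\}\ \ge\ 1-n^{-c}.
\]
\end{theorem}

For $\delta\in(0,1)$, the localization length $\ell_\delta(u)$ of a unit vector is the least size of a set $I$ with $\sum_{j\in I}u(j)^2\ge1-\delta$. At most $n^{\sD(\gamma)+\kappa}$ coordinates contribute to the sum in the theorem, and any $n^{\sD(\gamma)-2\kappa}$ of them carry mass at most $n^{-\kappa}$. This gives the following.

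\begin{corollary}
Fix $\gamma\in(1/2,1)$ and $\delta\in(0,1)$, and let $k$ be uniform in $\{1,\dots,\lfloor n^\gamma\rfloor\}$ and independent of $X$. Then $\log\ell_\delta(u_k)/\log n\to\sD(\gamma)$ in probability.
\end{corollary}

\begin{remark}[Phase diagram]
If $s_*>1$, the mobility edge is at $\gamma_*=1/s_*\in(1/2,1)$. This is always so for $\alpha\ge1$. From Definition \ref{def:exp}, $s_*\to2$ as $\sa\downarrow1$ and $s_*\to\alpha$ as $\sa\to\infty$. So for $\alpha<1$ the fractal phase is present when the matrix is nearly square, and absent when it is tall enough. For Cauchy entries, $s_*=1+\sv\sqrt{(\sa-1)/2}$. For example, $\sa=2$ gives $s_*\approx1.61$ and $\gamma_*\approx0.62$.
\end{remark}

\begin{remark}[Position in the spectrum]
We show in Section \ref{ss:density} that $\lambda_{\lceil n^\gamma\rceil}=(1+o(1))E_\gamma$, where
\begin{equation}\label{eq:Eg}
E_\gamma=\beta\,\bb^{1/\beta}\Big(\frac{1-\beta}{(1-\gamma)\log n}\Big)^{1/\beta-1},\qquad \bb=\frac{\Gamma(1-\beta)}{\sv\,\Gamma(1+\beta)} .
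\end{equation}
When $s_*>1$, the mobility edge of $X^TX$ therefore lies at the energy $(1+o(1))E_{\gamma_*}$.
\end{remark}

\begin{remark}[Scope]
Our assumption on the entries is stronger than the two-sided tail bound in \cite{BLX}. Also, Theorem \ref{thm:main} concerns all but a polynomially small fraction of the vectors. It makes no assertion about a prescribed index, or about the lowest $\sqrt n$ indices by themselves.
\end{remark}

\subsection{Related works}

The limiting spectral measure of $X^TX$ was found in \cite{BDG}. Tikhomirov \cite{Tik} bounded the smallest singular value from below without moment assumptions. For our model, the upper bound of \cite{BLX} and the lower bound of Han \cite{Han} determine it up to a power of $\log n$. For the vectors in Theorem \ref{thm:main} we know of no earlier bound better than that of \cite{BLX}, and of no lower bound on the localization length.

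For symmetric L\'evy matrices, a mobility edge at a fixed energy was predicted in \cite{CB,TBT}. Localization and delocalization in parts of the spectrum were proved in \cite{BG13,BG17,ALY}. Aggarwal, Bordenave and Lopatto \cite{ABL} established the predicted criterion for delocalization, and a sharp transition for $\alpha<1$ close to $0$ or $1$, by passing to a limiting tree. The transition studied here involves a polynomially small fraction of the spectrum, so it is invisible in that limit.

Extended non-ergodic states were predicted for the Rosenzweig--Porter model in \cite{KKCA} and established there in \cite{vSW}; see also \cite{CEH}. For the version of that model with heavy-tailed hopping, Monthus \cite{Mon} predicted the width of the resonances, and Biroli and Tarzia \cite{BT} the fractal dimension. Our $\sD(\gamma)$ agrees with their formula for $n^\gamma$ sites and hopping of tail index $s_*$. Note that this index is not the tail index $\alpha$ of our entries. A related picture for critical Erd\H os--R\'enyi graphs was proposed in \cite{Tar}, and the localized phase of those graphs was established in \cite{ADK}.

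Several ideas in our proof come from elsewhere. The linearization of the cavity equation, with its symmetry $q\leftrightarrow1-q$, goes back to \cite{AAT}. Fractional moments and transfer operators for heavy-tailed resolvents appear in \cite{BG13,TBT,ABL}. Deducing delocalization by contradiction from rare resonances is in the spirit of \cite{AW}. Tracking a spectral potential while rows are added comes from \cite{BSS,SV}.

\subsection{Notation}

Constants $C,c>0$ may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. We write $U\prec V$, or $V\succ U$, if $U\le n^{\eps}V$ w.o.p.\ for every $\eps>0$. Equivalently, $U\le n^{o(1)}V$ w.o.p.\ with a deterministic $o(1)$. Exceptional events of this kind are dropped without comment from expectations of polynomially bounded variables. We fix $\gamma\in(1/2,1)$ and put
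\[
\rho=n^{\gamma-1},\qquad \ee=(\log n)^{1-1/\beta},\qquad \Delta=\ee/\log n,\qquad \av{t}=\frac1n\sum_it_i .
\]
For an interval $J$, $\Pi(J)$ is the spectral projection of $X^TX$ and $\cN(J)$ is its rank. A \emph{vertex} is a row or a column, and $X^{(k)}$ is $X$ with the vertex $k$ deleted. If $F$ is a function of a vector $x$, then $F^{(i)}$ is its value at the vector $x^{(i)}$ obtained by setting $x_i=0$.

In the proofs we allow $X$ to have $(\sa+o(1))n$ rows and $(1+o(1))n$ columns, with the same entries. Every estimate is proved for arbitrary sequences of dimensions and parameters. It is therefore uniform over the matrices obtained by adding or deleting $O(\log n)$ vertices.

\section{Proof Strategy}

We begin with a heuristic. Near the energy $E_\gamma$, eigenvalues are created by a fraction $\rho$ of the columns, namely those unusually close to the span of the others. These columns interact through the rest of the matrix. The number $\Lambda(q)$ is the growth rate, in the length of a path, of the sum of the $2q$-th powers of the path amplitudes. So a column is coupled with amplitude at least $w$ to about $w^{-s_*}$ others. A fraction $\rho w$ of these have an energy within $w$ of its own. Resonances thus occur up to the width $w=\rho^{1/(s_*-1)}$, and a window of this width contains $n^\gamma w=n^{\sD(\gamma)}$ eigenvalues.

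The proof works with a resolvent at distance $\eta\ge n^{-\gamma}$ from the real axis. Its diagonal entry at a new vertex $x$ is $1/\bar\zeta$, where $\zeta=\zeta_0+x^TAx$ and $A$ is a block of the old resolvent. Section \ref{s:res} shows that $\zeta$ is close to a positive number, except with probability about $\rho$. For this we prove that $\cN(J)\prec n^\gamma|J|$ down to the scale of the level spacing.

We then follow the average of $|A_{ii}|^\beta h(\arg A_{ii})$ as vertices are added, where $h(\varphi)\asymp\varphi^q(\pi-\varphi)^{1-q}$. The exponent $1-q$ at $\varphi=\pi$ accounts for vertices near a resonance. Adding a row and a column multiplies this average by about $\Lambda(q)$. For $q>q_*$ this is a contraction, which bounds the localization length from above (Section \ref{s:loc}). For $q<q_*$ it is an expansion. If the resonances were too narrow, the expansion would continue for $C\log n$ steps and violate the trivial bound on the resolvent (Section \ref{s:deloc}). Three general lemmas, whose proofs do not depend on these sections, are collected in Section \ref{s:tech}.

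\section{The resolvent near the lower edge}\label{s:res}

\subsection{Adding a row or a column}

Let $x$ be a new row or column, independent of $X$, and let $\PP_x,\E_x$ integrate over $x$ only. Our matrices come in two types: type $\rc$ is indexed by the columns of $X$ and type $\rr$ by its rows. A new row is paired with type $\rc$, and a new column with type $\rr$. We omit the type when a statement holds for both.

Fix a large $t_0$. Divide $\mathbb R$ into \emph{cells}: the interval $[-t_0n^{-1/\alpha},t_0n^{-1/\alpha}]$ and, on either side of it, intervals whose endpoints have ratio $1+1/\log n$. Let $\cF$ record the cells of the $x_i$, and let $\bar x_i$ be the largest modulus in the cell of $x_i$. Given $\cF$, the $x_i$ are independent, with densities at most $C\log n/\bar x_i$. A bar on a real function of the moduli $|x_i|$ means that they are replaced by the $\bar x_i$. Since $\PP(\bar x_i^2>t)\le Ct^{-\beta}/n$, we have for $t,t_i\ge0$
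\begin{equation}\label{eq:tail}
\E\min(1,t\bar x_i^2)^p\le C_p\,t^\beta/n\quad(p>\beta),\qquad \PP\Big(\sum t_i\bar x_i^2>1\Big)\le C\av{t^\beta}.
\end{equation}
Given the moduli, the signs of the $x_i$ are independent and uniform. By hypercontractivity, for a symmetric matrix $M$ and a vector $m$,
\begin{equation}\label{eq:hyp}
\Big|x^TMx-\sum x_i^2M_{ii}\Big|^2\prec\cV_M:=\sum_{i\ne j}x_i^2x_j^2|M_{ij}|^2,\qquad \Big|\sum m_ix_i\Big|^2\prec\sum|m_i|^2x_i^2 .
\end{equation}
In particular, $x^TMx\prec\sum x_i^2M_{ii}$ if $M\succeq0$. Put
\[
H^\rc=X^TX,\quad H^\rr=XX^T,\quad Q^\rc=(H^\rc+\ee)^{-1},\quad Q^\rr=\ee(H^\rr+\ee)^{-1},
\]
and $d_i=Q_{ii}$, $L=1+\sum x_i^2d_i$. The diagonal entry of $Q$ at a new row is $(1+x^TQ^\rc x)^{-1}$, and at a new column it is $(\ee+x^TQ^\rr x)^{-1}$. We have $d_i\le1/\ee$ and $L\le\bar L\le2L$. As $\bar x_i^2d_i/\bar L\le\min(1,\bar x_i^2d_i)$, \eqref{eq:tail} gives
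\begin{equation}\label{eq:L}
\E_x\frac{\sum t_i\bar x_i^2}{\bar L}\prec\av{t/d},\qquad \E_x\frac{\bar\cV_M}{\bar L^2}\prec\frac1{n^2}\sum_{i,j}\frac{|M_{ij}|^2}{d_id_j}.
\end{equation}
The weights $d_i$ will absorb the very large entries of $X$.

\begin{lemma}\label{lem:Q}
(i) W.o.p., $Q\preceq n^{o(1)}\diag(d)$. Consequently $\diag(1/d)\preceq n^{o(1)}(H+1)$ and $\sum_jQ_{ij}^2/(d_id_j)\prec1$. Outside an $\cF$-measurable event of $\PP_x$-probability $\prec n^{-1/2}$, we have w.o.p.\ $|1+x^TQx-L|\le n^{-1/5}L$.

(ii) W.o.p., $\Gamma(1-\beta)\av{d^\beta}$ equals $\sv+o(1)$ for type $\rc$ and $\bb+o(1)$ for type $\rr$.
\end{lemma}

\begin{proof}
(i) Let $X'$ keep the entries of $X$ of modulus larger than $n^\eps$, and define $H'$ from $X'$. The matrix Bernstein inequality gives $\|X-X'\|\prec n^\eps$. So the forms $H+1$ and $H'+1$ agree up to a factor $n^{3\eps}$. The nonzero entries of $X'$ form a bipartite graph with edge probability at most $Cn^{-1-\alpha\eps}$. Counting trees shows that w.o.p.\ its components have at most $\log n$ vertices. Then $(H'+1)^{-1}$ is block diagonal with blocks of at most that size, so it is at most $\log n$ times its diagonal. Hence $Q\preceq n^{7\eps}\diag(d)$. The last assertion follows from \eqref{eq:hyp} and \eqref{eq:L}, with the event $\{\bar\cV_Q>n^{-1/2}\bar L^2\}$.

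(ii) Replacing a row changes $Q^\rc$ by at most $2/\ee$ in trace norm. The same holds for a column and $Q^\rr$. McDiarmid's inequality, applied to $\av{(d+\delta)^\beta}$ for small $\delta$, gives $\av{d^\beta}=\E\av{d^\beta}+o(1)$ w.o.p. Deleting a vertex changes $\av{d^\beta}$ by $o(1)$.

Pass to a subsequence along which the two expectations, multiplied by $\Gamma(1-\beta)$, tend to $\sv',\bb'\in[0,\infty]$. We have $0\preceq Q^\rr\preceq1$ and
\begin{equation}\label{eq:trace}
\av{d^\rr}=\sa-1+\ee\av{d^\rc}+o(1),
\end{equation}
so $0<\bb'<\infty$. By (i) and Lemma \ref{lem:sum}, $d_1^\rc$ converges in law to $(\bb'^{1/\beta}\mathsf S)^{-1}$, where $\E e^{-t\mathsf S}=e^{-t^\beta}$. By the tail bound in that lemma and $d_1^\rc\le1/\ee$, each moment of $d_1^\rc$ stays bounded. So $0<\sv'<\infty$, and likewise $d_1^\rr$ converges in law to $(1+\sv'^{1/\beta}\mathsf S)^{-1}$. The expectation of \eqref{eq:trace} now gives $\sa\int_0^\infty e^{-t-\sv't^\beta}dt=\sa-1$. Thus $\sv'=\sv$ and $\bb'=\sa\Gamma(1-\beta)\mathsf I_1/\Gamma(\beta)=\bb$.
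\end{proof}

\subsection{The columns responsible for small singular values}

Let $X_\circ$ consist of the first $\lfloor(1+\sa)n/2\rfloor$ rows of $X$. Lemma \ref{lem:Q} applies to it, with a different aspect ratio. For a constant $\kappa_0>0$ put
\[
\cL=\{j:\ Q^\rc(X_\circ)_{jj}>\kappa_0/\ee\}.
\]
Regard column $j$ as a new column $x$, and let $d_i^\circ$ be the type $\rr$ weights of $X_\circ^{(j)}$. By Lemmas \ref{lem:Q} and \ref{lem:sum}, w.o.p.
\begin{equation}\label{eq:Omega}
\one_{j\in\cL}\le\one_\Omega+\one_{\Omega'},\qquad \Omega=\Big\{\sum\bar x_i^2d_i^\circ\le3\ee/\kappa_0\Big\},\qquad \PP_x(\Omega)\le n^{-c},\quad\PP_x(\Omega')\prec n^{-1/2},
\end{equation}
where $\Omega'\in\cF$. The bound on $\PP_x(\Omega)$ remains true if one term of the sum is omitted.

\begin{proposition}\label{prop:prune}
For every $K\ge1$ there is $\kappa_0>0$ such that
\[
\cN(J)\prec1+\sum_{j\in\cL}\Pi(J)_{jj}\qquad\text{for all intervals }J\subset[0,K\ee].
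\]
Moreover, $\cN([0,K\ee])\le n^{1-c}$ w.o.p., for some $c=c(K)>0$.
\end{proposition}

\begin{proof}
Let $\one_\cL$ be the coordinate projection. We show that w.o.p.\ $H^\rc+\one_\cL\succeq2K\ee$ on a subspace of codimension $\prec1$. A unit vector in this subspace and in the range of $\Pi(J)$ has mass at least $\ee$ on $\cL$, which gives the first claim. The second follows from the first, \eqref{eq:Omega} and McDiarmid's inequality.

Start from $G=(X_\circ^TX_\circ+\ee+\one_\cL)^{-1}$. We use two operations. \emph{Adding} one of the remaining rows $x$ replaces $G$ by $G-yy^T$, where $y=Gx/\sqrt{1+x^TGx}$. \emph{Cutting} replaces the top eigenvalue of $G$ by $0$. At all times, $G$ is the inverse of the current quadratic form restricted to a subspace, whose codimension is the number of cuts. Both operations decrease $G$. So w.o.p.\ we always have $\|G\|\le1/\ee$, $G_{jj}\le\kappa_0/\ee$ and $\av{G_{jj}^\beta}\le C$.

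Fix an integer $2\le k\le2\log n$ and $1\le g\le1/(3\ee)$. Put
\[
\Phi=\tr G^k,\qquad P=G+kG\,\one\{G\ge g/2\},\qquad \mathcal R=g\,(k\kappa_0/\ee)^{\beta-1}.
\]
\emph{Claim.} Suppose that $\av{P_{jj}^\beta}\le C$, that $\Phi\ge kng^k$, and that $\mathcal R$ exceeds a large constant. Then adding a row lowers $\Phi$ by at least $ck\mathcal R\Phi/n$ in expectation. The constants do not depend on $\kappa_0$.

For $s\in[0,1]$ let $m_l(s)=y^T(G-syy^T)^ly\ge0$. Then $m_l'=-\sum_{i+j=l-1}m_im_j$, so $m_l$ and $|m_l'|$ are decreasing. The decrease of $\Phi$ is $k\int_0^1m_{k-1}(s)ds$. Use coordinates in an eigenbasis of $G$, with eigenvalues $g_a$. Since $y_a^2\le g_a^2x_a^2$,
\begin{align*}
|m_{k-1}'(0)|&\le2\sum_ay_a^2g_a^{k-1}\sum_{b:\,g_b\le g_a}g_bx_b^2\min\big\{k,(1-g_b/g_a)^{-1}\big\}\\
&\le4(x^TPx)\,m_{k-1}(0)+2kg^k(x^TGx)^2 ,
\end{align*}
where we separated $g_a\ge g$ from $g_a<g$. On the event $\{x^TPx\le12C_1\}$, integration over a short interval of $s$ shows that $\Phi$ decreases by at least $ck\,x^TG^{k+1}x-Ck^2g^k$.

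Return to the standard basis, and condition on moduli with $\sum x_j^2P_{jj}\le C_1$. The event above then fails with probability at most $1/12$. A nonnegative quadratic form in random signs has second moment at most three times its squared mean. So the expectation of $x^TG^{k+1}x$ on that event is at least $\frac12\sum x_j^2(G^{k+1})_{jj}$. Let $C_1$ be large. By \eqref{eq:tail} and $P_{jj}\le2k\kappa_0/\ee$,
\[
\E\Big[x_j^2;\ \sum_lx_l^2P_{ll}\le C_1\Big]\ge\frac12\E\Big[x_j^2;\ x_j^2\le\frac{\ee}{2k\kappa_0}\Big]\ge\frac cn\Big(\frac{k\kappa_0}\ee\Big)^{\beta-1}.
\]
Finally, $\tr G^{k+1}\ge g(\Phi-ng^k)\ge g\Phi/2$ and $k^2g^k\le k\Phi/n$. This proves the claim.

As long as $\Phi\ge kng^k$, cut if $\|G\|^k\ge\Phi/\log^2n$, and add a row otherwise. Before this procedure stops, $\log\Phi$ can decrease by at most $k\log(1/(\ee g))$. So the number of cuts is $\prec1$. By interlacing, each added row lowers $\Phi$ by a fraction at most $1/\log^2n$. Suppose that $\av{P_{jj}^\beta}\le C$ throughout and that $\mathcal R\ge C'\log(1/(\ee g))$ with $C'$ large. The claim and the Chernoff bound for adapted sums then show that w.o.p.\ the procedure stops before half of the rows outside $X_\circ$ are used.

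We run it twice. First let $k$ be a large constant and $g=\ee^{-1+\beta/2}$. Here $P\preceq(k+1)G$ and $\mathcal R\ge c\,\ee^{-\beta/2}$. Afterwards at most $n\ee/\log n$ eigenvalues of $G$ are $\ge1/(20K\ee)$. Next let $k=\lceil\log n\rceil$ and $g=1/(10K\ee)$. Now $\tr(P-G)\le2n$, so $\av{P_{jj}^\beta}\le C$. Also $\mathcal R\asymp\kappa_0^{\beta-1}/K$, which is large enough when $\kappa_0$ is small. At the end $\|G\|\le(kn)^{1/k}g\le3g$, so $H^\rc+\ee+\one_\cL\succeq3K\ee$ on the remaining subspace.
\end{proof}

\subsection{The cavity relation}

From now on $z=E+\ii\eta$, with $0\le E\le(1+o(1))E_\gamma$ and $n^{-\gamma}\le\eta\le n^{-c}$. Put $\omega=e^{\ii\eta}$ and
\[
\cG=\begin{pmatrix}-\bar\omega z&X^T\\X&-\omega\end{pmatrix}^{-1},\qquad A^\rc=\omega(H^\rc-z)^{-1},\qquad A^\rr=\omega\bar z(\bar z-H^\rr)^{-1}.
\]
The diagonal blocks of $\cG$ are $A^\rc$ and $-\overline{A^\rr}$. We write
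\[
Y_i=\Im A_{ii}=\Im\cG_{ii},\qquad \Theta=\av{Y^\beta}^{1/\beta}.
\]
By the Schur complement formula, the diagonal entry of $A$ at a new vertex is $1/\bar\zeta$, where
\[
\zeta=\zeta_0+x^TAx,\qquad \zeta_0=\omega\ \text{ for a row},\qquad\zeta_0=-\omega\bar z\ \text{ for a column}.
\]
Its imaginary part is $\Yn=\Im\zeta/|\zeta|^2$. In both cases $\eta/2\le\Im\zeta_0\le\eta$, which is the purpose of the phase $\omega$. It follows that $\Im\cG\succeq\frac\eta2\cG^*\cG$ and $\|\cG\|\le2/\eta$.

At an eigenvalue $s$ of $H$ we have $\Im A^\rc\asymp\eta(s+1)/|s-z|^2$ and $\Im A^\rr\asymp\eta(s+|z|^2)/|s-z|^2$. Thus $A^*(H+1)A\preceq C\Im A/\eta$. With Lemma \ref{lem:Q} we obtain the Ward inequalities
\begin{equation}\label{eq:ward}
\sum_k|\cG_{ik}|^2\le\frac{2Y_i}\eta,\qquad\sum_j\frac{|A_{ij}|^2}{d_j}\prec\frac{Y_i}\eta .
\end{equation}
Also, for every column $j$,
\begin{equation}\label{eq:PiY}
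\Pi([E-\eta,E+\eta])_{jj}\le C\eta Y_j .
\end{equation}
In the rest of this subsection we assume that, for all admissible dimensions,
\begin{equation}\label{eq:H}
\frac1n\sum_{\lambda_a\le E+\Delta}\frac1{|\lambda_a-z|}\prec r,\qquad\text{where $r$ is deterministic and }\ \rho+\eta\le r\le n^{-c}.
\end{equation}
Let $\mathfrak l=\log^3n$. Let $a_i$ be the point of the real interval $[d_i/\mathfrak l,\mathfrak ld_i]$ closest to $A_{ii}$, and put $b_i=|A_{ii}-a_i|\ge Y_i$.

\begin{lemma}\label{lem:reg}
We have $\av{b/d}\prec r$ and, w.o.p., $\av{|A_{ii}-d_i|^\beta}=o(1)$. In particular, Lemma \ref{lem:Q}(ii) holds with $a_i$ or $|A_{ii}|$ in place of $d_i$.
\end{lemma}

\begin{proof}
Let $B=\sum_{\lambda_a\le E+\Delta}|\lambda_a-z|^{-1}u_au_a^T$, with left singular vectors in place of the $u_a$ for type $\rr$. Lemma \ref{lem:Q} gives $\av{B_{ii}/d_i}\prec n^{-1}\tr B(H+1)\prec r$. By functional calculus,
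\begin{equation}\label{eq:fc}
|A|\preceq C(\log n)Q+B,\qquad\Im A\preceq n^{o(1)}\eta Q+B,\qquad\Re A^\rc\succeq cQ^\rc-CB .
\end{equation}
Hence $b_i/d_i\prec\eta+B_{ii}/d_i+\one\{\Re A_{ii}\le d_i/\mathfrak l\}$. For type $\rc$ the indicator is at most $CB_{ii}/d_i$.

For type $\rr$ it is at most $Z_i=\phi(\mathfrak l\Re A_{ii}/d_i)$, where $\phi$ is $1$ on $(-\infty,1]$, $0$ on $[2,\infty)$, and linear in between. Deleting a row $k\ne i$ changes $A_{ii}$ by $A_{ik}^2/A_{kk}$ and lowers $d_i$ by $Q_{ik}^2/d_k$. So it changes $Z_i$ by at most
\[
\frac{\mathfrak l\,|A_{ik}|^2}{d_i|A_{kk}|}+\frac{CQ_{ik}^2}{d_id_k}.
\]
By \eqref{eq:ward} and Lemma \ref{lem:Q}, $Z=\sum Z_i$ changes by $\prec1/\eta\le nr$. Now let $x$ be a new row, and $d=(1+x^TQ^\rc x)^{-1}$. If $x^TBx\le c/d$ with $c$ small, then \eqref{eq:fc} gives $\Re\zeta\ge c/d$ and $|\zeta|\le C\log n/d$. In that case $\Re(1/\bar\zeta)>2d/\mathfrak l$, so the new row contributes $0$ to $Z$. By Lemma \ref{lem:Q}(i) and \eqref{eq:L}, the opposite case has $\PP_x$-probability $\prec n^{-1/2}+r\le2r$. Lemma \ref{lem:mom} yields $Z\prec nr$, and the first claim follows.

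For every large constant $K$ we have $|A-Q|\preceq(C/K)(Q+1)+B'$, where $B'\succeq0$ and $\tr B'\prec\cN([0,K\ee])+nr$. The second claim follows from Proposition \ref{prop:prune} and $\av{d^\beta}\le C$. For the last one, note that $|a_i-d_i|\le|A_{ii}-d_i|$.
\end{proof}

Call $i$ \emph{good} if $a_i\ge c_0$ and $b_i\le c_0/10$, for a small constant $c_0$. Since $a_i\le\mathfrak l/\ee$, the lemma shows that w.o.p.\ there are $n^{1-o(1)}$ good indices. For these $Y_i\ge c\eta$, so $\eta\prec\Theta\prec r$. Next come the Wegner-type estimates.

\begin{lemma}\label{lem:weg}
Let $0\le\vartheta<1/2$ and $\vartheta\le p\le1$. Simultaneously for all $i$, $0<t\le1$ and $y>0$,
\begin{gather*}
\E_x\big[|\zeta|^{-p}\,\big|\,\cF\big]\prec(1+\bar x_i^2|A_{ii}|)^{-\vartheta},\qquad \E_x\big[(\Im\zeta)^{-1/3}\,\big|\,\cF\big]\prec\Theta^{-1/3},\\
\PP_x\big(|\zeta|\le t,\ \Im\zeta\le y\,\big|\,\cF\big)\prec t\min(1,y/\Theta)^{1/3}.
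\end{gather*}
\end{lemma}

\begin{proof}
A quadratic polynomial with leading coefficient $a$ has modulus at most $s$ on a set of measure at most $4\sqrt{s/|a|}$. Integrating in $x_i$ alone, we get
\begin{equation}\label{eq:onevar}
\E_x[|\zeta|^{-\vartheta}\mid\cF]\prec(\bar x_i^2|A_{ii}|)^{-\vartheta},\qquad\E_x[(\Im\zeta)^{-1/3}\mid\cF]\prec(\bar x_i^2Y_i)^{-1/3}.
\end{equation}
The probability $\PP_x(\bar x_i^2Y_i\ge s)$ is either $1$ or at least $c(Y_i/s)^\beta/n$. So $\max_i\bar x_i^2Y_i\succ\Theta$, which proves the second estimate.

By \eqref{eq:ward}, each good $i$ has $|A_{ij}|\ge c_0/10$ for at most $Cn^\gamma$ indices $j$. Fix $\eps>0$. Split the good indices into three equal groups and choose from each in turn. W.o.p.\ we find, in an $\cF$-measurable way, three good indices with $n^{-\eps}\le\bar x_i\le1$ and with $|A_{ij}|<c_0/10$ for each pair. Condition on all other coordinates. The three chosen ones have joint density $\prec n^{3\eps}$ on a box in $[-1,1]^3$. On this box $\zeta$ is a quadratic polynomial whose Hessian has norm at most $\mathsf h=C\mathfrak l/\ee$, and the Hessian of $\Re\zeta$ is at least $c$. Therefore every plane meets $\{|\Re\zeta|\le t\}$ in an elliptic annulus or disc of area at most $Ct$.

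Let $U$ be the supremum of $|\zeta|$ on the box. We claim that $\{|\zeta|\le t\}$ has volume $\prec t/(1+U)$ in the box. For $U\le C\mathsf h$ this follows from the area bound. For larger $U$, if the set is nonempty, some partial derivative of $\Re\zeta$ or $\Im\zeta$ has modulus at least $cU$ at one point. It then has modulus at least $cU/2$ on the whole box, and the claim follows again. As $\eps$ is arbitrary,
\[
\PP_x(|\zeta|\le t\mid\cF)\prec t\,\E_x[(1+|\zeta|)^{-1}\mid\cF].
\]
Together with \eqref{eq:onevar} and $|\zeta|\ge\eta/2$, this gives the first estimate.

Let $U'$ be the supremum of $\Im\zeta$ on the box. The function $\sqrt{\Im\zeta}$ is the Euclidean norm of an affine map. Project this map on its direction at a maximizer. This shows that, within the box, $\{\Im\zeta\le y\}$ lies in a slab of width $C\min(1,y/U')^{1/2}$. Apply the area bound on the planes of the slab. Since $U'\ge\Im\zeta$, the third estimate follows from the second.
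\end{proof}

Put $\zeta_i=x_i^2A_{ii}$ and
\[
S=\Re\zeta_0+\sum x_i^2a_i,\qquad W=\sum x_i^2b_i+\cV_A^{1/2},\qquad T=\Im\zeta_0+\sum x_i^2Y_i .
\]
By \eqref{eq:hyp}, $|\zeta-S|\prec\eta+W$ and $\Im\zeta\prec T$. Fix a small $\eps>0$, and call $x$ \emph{calm} if
\[
S\ge\Delta\qquad\text{and}\qquad W\le n^{-3\eps}L .
\]
For calm $x$ we have $L\prec S\prec L$ and $|\zeta-S|\prec n^{-3\eps}S$. Moreover,
\begin{equation}\label{eq:Xi}
\one\{x\text{ is not calm}\}\le Cn^{6\eps}\,\Xi,\qquad \Xi=\one\{\bar S\le C\Delta\}+\frac{\sum\bar x_i^2b_i}{\bar L}+\frac{\bar\cV_A}{\bar L^2}.
\end{equation}
The variable $\Xi$ is $\cF$-measurable. Its first term vanishes for a row, and has expectation $\prec\rho$ for a column by Lemma \ref{lem:sum}. By \eqref{eq:L}, \eqref{eq:ward} and Lemma \ref{lem:reg}, the other two have expectations $\prec r$ and $\prec r/(n\eta)\le\rho$. So $\E_x\Xi\prec r$.

\subsection{The density of small singular values}\label{ss:density}

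\begin{proposition}\label{prop:dens}
If $J\subset[0,(1+o(1))E_\gamma]$ is an interval with $|J|\ge n^{-\gamma}$, then $\cN(J)\prec n^\gamma|J|$.
\end{proposition}

\begin{proof}
Let $\mathbf H(\eta,r)$ be the statement that $\cN(J)\prec nr\eta$ for all admissible dimensions and all such intervals of length $\eta$. If $\rho+\eta\le r\le n^{-c}$, it implies \eqref{eq:H}. We show that it then implies $\mathbf H(\eta,\rho+n^{-c_1}r)$, with a fixed $c_1>0$.

Regard column $j$ as new. For calm $x$ we have $Y_j\prec T/L^2\prec\eta+\Xi$. In general, $\E_x[Y_j\mid\cF]\le\E_x[|\zeta|^{-1}\mid\cF]\prec1$. Since $\eps$ in \eqref{eq:Xi} is arbitrary, $\E_x[Y_j\mid\cF]\prec\min(1,\eta+\Xi)$. Take $\cL$ from Proposition \ref{prop:prune} with $K\ee\ge2E_\gamma$. By \eqref{eq:Omega},
\[
\E_x[\one_{j\in\cL}Y_j]\prec n^{-1/2}+\E_x[\one_\Omega(\eta+\Xi)]\prec\rho+n^{-c_1}r .
\]
For the second term of $\Xi$ we used $\bar x_i^2b_i/\bar L\le(b_i/d_i)\min(1,\bar x_i^2d_i)$ and omitted the $i$-th term from the definition of $\Omega$. Now apply Lemma \ref{lem:mom} with $Z=\cN(J)$, $Z_j=\eta Y_j\one_{j\in\cL}$ and $E\in J$. Its other hypotheses follow from Proposition \ref{prop:prune}, \eqref{eq:PiY} and interlacing. This proves the implication.

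Finitely many iterations lead from $\mathbf H(\eta,r)$ to $\mathbf H(\eta,\rho+\eta)$. For small $c_2$, Proposition \ref{prop:prune} gives $\mathbf H(n^{-c_2},2n^{-c_2})$. If $\eta\le n^{-c_2}$ and $n^{-c_2/2}\eta\le\eta'\le\eta$, then $\mathbf H(\eta,\rho+\eta)$ trivially implies $\mathbf H(\eta',2n^{-c_2/2})$. Alternating these steps finitely often, we reach $\mathbf H(n^{-\gamma},\rho+n^{-\gamma})$. Finally, $n^{-\gamma}\le\rho$ because $\gamma>1/2$.
\end{proof}

\emph{From now on $n^{-\gamma}\le\eta\le\rho$, so that \eqref{eq:H} holds with $r=2\rho$.} If $|\zeta|\le\Delta/2$, then w.o.p.\ $x$ is not calm. So for $t,y\le\Delta/2$, Lemma \ref{lem:weg} and \eqref{eq:Xi} give
\begin{equation}\label{eq:up}
\PP_x(|\zeta|\le t,\ \Im\zeta\le y)\prec\rho t\min(1,y/\Theta)^{1/3},\qquad \E_x[\Yn;\Yn\ge1/y]\prec\rho\min(1,y/\Theta)^{1/3}.
\end{equation}
The second bound follows from the first by a dyadic sum, since $\Yn\le1/|\zeta|$. There is a matching lower bound.

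\begin{lemma}\label{lem:low}
Let $E/E_\gamma\to1$, let $x$ be a new column, and fix $\eps>0$. For $\Theta\le t\le\Delta/8$,
\[
\PP_x\big(-t\le\Re\zeta\le0,\ n^{-\eps}\Theta\le\Im\zeta\le n^\eps\Theta\big)\succ\rho t .
\]
Moreover, $\E_x(\Yn-n^{-\eps}/\Theta)_+\succ\rho$.
\end{lemma}

\begin{proof}
We may take $\eps$ small. By Markov's inequality, $n^{1-o(1)}$ good indices $k$ satisfy $Y_k\le n^{\eps/2}\Theta$. For such $k$ consider the events
\[
S^{(k)}\le-2\Delta,\qquad W^{(k)}\le n^{-\eps},\qquad T^{(k)}\le n^{\eps/2}\Theta,\qquad\sum_{j\ne k}x_j^2|A_{kj}|^2\le n^{-\eps}.
\]
The first has probability $\succ\rho$ by Lemma \ref{lem:sum}. The others have probability $1-o(1)$ by \eqref{eq:tail}, \eqref{eq:L}, \eqref{eq:ward} and the tightness of $L$. All four are decreasing in the moduli. By the Harris inequality, they hold together with probability $\succ\rho$.

On their intersection, w.o.p.\ $\Re\zeta^{(k)}\in[-2E,-\Delta]$ and $|(Ax^{(k)})_k|\le n^{-\eps/3}$. Also $c\le\Re A_{kk}\prec1$. Hence $\Re\zeta\in[-t,0]$ when $x_k$ lies in a certain subinterval of $[n^{-o(1)},1]$ of length $\succ t$. This has conditional probability $\succ t/n$, and then w.o.p.\ $\Im\zeta\le n^\eps\Theta$. Only $\prec1$ coordinates of $x$ exceed $n^{-o(1)}$, so we may sum over $k$ at the cost of a factor $n^{o(1)}$. This gives probability $\succ\rho t$. By \eqref{eq:up}, the part with $\Im\zeta<n^{-\eps}\Theta$ has probability $\prec n^{-\eps/3}\rho t$.

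For the last claim, use $t=\Theta$ and an arbitrarily small $\eps'$ in place of $\eps$. On the resulting event, $\Yn\ge n^{-\eps'}/(2\Theta)$.
\end{proof}

Take $\eta=n^{-\gamma}$ and $E\in[E_\gamma-\Delta,E_\gamma]$. The lemma gives $\E\tr\Im A^\rc\succ n^\gamma$. The eigenvalues above $E_\gamma+\Delta$ contribute $\prec n\eta=n^{1-\gamma}$. Integrating over $E$, we obtain $\E\cN([0,E_\gamma+\Delta])\succ n^\gamma$. As $\gamma>1/2$, McDiarmid's inequality removes the expectation. Applying this and Proposition \ref{prop:dens} to exponents near $\gamma$, we conclude that
\begin{equation}\label{eq:loc}
\lambda_{\lceil n^\gamma\rceil}=(1+o(1))E_\gamma\qquad\text{w.o.p.}
\end{equation}

\subsection{The linearized relation}

Put $\sigma_i=S^{(i)}+\zeta_i$. Call the index $i$ \emph{isolated} if
\begin{itemize}
\item[(I1)] $x^{(i)}$ is calm and $\sum_{j\ne i}x_j^2|A_{ij}|^2\le n^{-6\eps}|A_{ii}|L^{(i)}$, and
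\item[(I2)] $|\sigma_i|\ge n^{-\eps}S^{(i)}$.
\end{itemize}
Both conditions depend only on the moduli. Recall that $1/(n\eta)\le\rho$. By \eqref{eq:L}, \eqref{eq:ward} and \eqref{eq:Xi}, the failure of (I1) is contained in an event $F_i$, determined by the cells of the $x_j$ with $j\ne i$, such that
\begin{equation}\label{eq:Fi}
\PP_x(F_i)\prec n^{6\eps}\rho .
\end{equation}
If $i$ is isolated, then $\zeta=\zeta^{(i)}+2x_i(Ax^{(i)})_i+\zeta_i$ and \eqref{eq:hyp} give
\begin{equation}\label{eq:iso}
|\zeta-\sigma_i|\prec n^{-3\eps}(S^{(i)}+|\zeta_i|)\le3n^{-2\eps}|\sigma_i| .
\end{equation}

For $\max(\beta,\frac12)<q<1$ and $\tau\in\mathbb R$, define on $(0,\pi)$ and on the upper half-plane
\begin{equation}\label{eq:h}
h(\varphi)=\varphi^q(\pi-\varphi)^{1-q}e^{\tau\varphi},\qquad f(\zeta)=|\zeta|^{-\beta}h(\arg\zeta),\qquad\theta(\zeta)=\sin\arg\zeta .
\end{equation}
Then $h(\arg\zeta)\asymp\theta(\zeta)^q$ if $\Re\zeta\ge0$, and $h(\arg\zeta)\asymp\theta(\zeta)^{1-q}$ if $\Re\zeta\le0$. Put
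\[
\varphi_i=\arg A_{ii},\qquad\theta_i=\sin\varphi_i,\qquad V_i=|A_{ii}|^\beta h(\varphi_i).
\]
The value of $V$ at the new vertex is $f(\zeta)$. For $\mathcal K\subset(0,\infty)$ let
\begin{equation}\label{eq:R}
R(\varphi,\mathcal K)=\frac1{h(\varphi)}\int_{\mathcal K}f(1+te^{\ii\varphi})\,\frac{\beta\,dt}{t^{1+\beta}},\qquad\nu_q=\frac{\beta\,\Gamma(2\beta)\,\Gamma(q-\beta)}{\Gamma(q+\beta)} .
\end{equation}
Lemma \ref{lem:T} compares $R$ with $\nu_q$. The density of $x_i^2$ is $(1+o(1))\beta t^{-1-\beta}/n$ for $t\ge n^{-1/\beta}\log n$. For $s>0$, a change of variables gives
\begin{equation}\label{eq:scale}
\int_{\{t:\ t|A_{ii}|/s\in\mathcal K\}}f(s+tA_{ii})\,\frac{\beta\,dt}{n\,t^{1+\beta}}=\frac1n\,s^{-2\beta}\,V_i\,R(\varphi_i,\mathcal K).
\end{equation}
By Lemmas \ref{lem:reg} and \ref{lem:sum}, $S^{(i)}$ converges in law to $1+\sv^{1/\beta}\mathsf S$ for a row and to $\bb^{1/\beta}\mathsf S$ for a column. The tail bound in Lemma \ref{lem:sum} gives uniform integrability. So w.o.p.\ $\E_x[(S^{(i)})^{-2\beta};S^{(i)}\ge\Delta]=\mu+o(1)$, where $\mu$ is $\mu_{\rm row}=\mathsf I_2/\Gamma(2\beta)$ or $\mu_{\rm col}=1/(\beta\Gamma(2\beta)\bb^2)$. Using $\sa\beta\sv\mathsf I_1=1$, we find
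\begin{equation}\label{eq:Lam}
\sa\,\mu_{\rm row}\,\mu_{\rm col}\,\nu_q^2=\Lambda(q).
\end{equation}

\section{Localization}\label{s:loc}

\begin{proposition}\label{prop:upper}
Let $q_*<q<1$ and $2q\gamma\ge1$. Put $\eta=\rho^{1/(2q-1)}\in[n^{-\gamma},\rho]$. Then $\E Y_j^q\prec\eta^q$ for every column $j$ and all $0\le E\le(1+o(1))E_\gamma$.
\end{proposition}

\begin{proof}
By \eqref{eq:Lam} there is $\nu>\nu_q$ with $\sa\mu_{\rm row}\mu_{\rm col}\nu^2<1$. Choose $\tau$ by Lemma \ref{lem:T}(i). Since $f(\zeta)$ and $\Yn$ are $O(1/\eta)$, we may discard the exceptional event of Lemma \ref{lem:weg} throughout. For small $\eps$ put
\[
\delta=n^{7\eps/(2q-1)}\eta,\qquad\psi(y)=\min(\delta^{1-2q}y^q,\,y^{1-q}),\qquad p_0=\beta+1-q<1 .
\]
The function $\psi$ is increasing and subadditive, and $y^{1-q}\le\delta^{1-q}+\psi(y)$. Also $\rho\delta^{1-2q}=n^{-7\eps}$ and $\rho\delta^{1-q}\le n^{C\eps}\eta^q$. Our error terms are
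\[
\cE_p=|\zeta|^{-p}\Big(\delta^{1-q}\one\{x\text{ is not calm}\}+\sum_{i\text{ not isolated}}\psi(\Im\zeta_i)\Big).
\]

\emph{Step 1: reduction to single coordinates.} We claim that w.o.p.
\begin{equation}\label{eq:step1}
\E_xf(\zeta)\le(1+o(1))\sum_i\E_x[f(\sigma_i);S^{(i)}\ge\Delta]+n^{o(1)}\big(\eta^q+\E_x\cE_{p_0}\big).
\end{equation}
Condition on the moduli, and let $T'=\Im\zeta_0+\sum_{i\text{ not isolated}}\Im\zeta_i$.

Suppose first that some index $i_0$ is isolated, and let $\sigma=\sigma_{i_0}$. By \eqref{eq:iso}, $\zeta$ (w.o.p.) and all $\sigma_i$ with $i$ isolated equal $\sigma(1+O(n^{-\eps}))$. If $\theta(\sigma)\ge n^{-\eps/2}$, then $f(\zeta)=(1+o(1))f(\sigma)$. Otherwise let $\hat q=q$ if $\Re\sigma>0$, and $\hat q=1-q$ if not. At each of these points $f$ then equals $(c_\pm+o(1))|\sigma|^{-\beta-\hat q}$ times the $\hat q$-th power of the imaginary part, where $c_\pm>0$ depends on the sign of $\Re\sigma$. The average of $\Im\zeta$ over the signs is $T$. By concavity, that of $(\Im\zeta)^{\hat q}$ is at most $T'^{\hat q}+\sum_{i\text{ isolated}}(\Im\sigma_i)^{\hat q}$. Also $f(\zeta)\le C|\zeta|^{-\beta}$, and $\hat q=q$ when $x$ is calm.

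Thus the sign average of $f(\zeta)$ is at most $(1+o(1))\sum_{i\text{ isolated}}f(\sigma_i)$ plus $n^{o(1)}$ times the sign average of
\[
|\zeta|^{-\beta}\min(1,T'/|\zeta|)^q\quad\text{if $x$ is calm},\qquad\qquad|\zeta|^{-p_0}\,T'^{1-q}\quad\text{if not}.
\]
This also holds when no index is isolated, because then $\Im\zeta\prec T=T'$. The second expression is at most $2\cE_{p_0}$. In the first we have $|\zeta|\ge\Delta/2\ge\delta$, and hence $|\zeta|^{-\beta}\min(1,y/|\zeta|)^q\le|\zeta|^{-p_0}\psi(y)$ for all $y$. By subadditivity, it is $\prec\eta^q+\cE_{p_0}$. This proves \eqref{eq:step1}.

\emph{Step 2: the error terms.} We claim that
\begin{equation}\label{eq:step2}
\E_x\cE_{p_0}\prec n^{C\eps}\eta^q+n^{-c\eps}\av V,\qquad\E_x\cE_1\prec n^{C\eps}\eta^q+\av V .
\end{equation}
Let $p\in\{p_0,1\}$ and $r_i=\bar x_i^2|A_{ii}|$, so that $\Im\zeta_i\le r_i\theta_i$. Lemma \ref{lem:weg} gives $\E_x[|\zeta|^{-p}\mid\cF]\prec(1+r_i)^{q-1}$. By \eqref{eq:Xi}, the first term of $\cE_p$ contributes $\prec n^{6\eps}\rho\delta^{1-q}$. Next,
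\[
(1+r_i)^{q-1}\psi(r_i\theta_i)\le\big(\delta^{1-q}+\delta^{1-2q}\theta_i^q\big)\min(1,r_i)^q .
\]
The event $F_i$ is independent of $r_i$. By \eqref{eq:tail} and \eqref{eq:Fi}, the indices failing (I1) contribute
\[
\prec n^{6\eps}\rho\big(\delta^{1-q}\av{|A_{ii}|^\beta}+\delta^{1-2q}\av V\big)\prec n^{C\eps}\eta^q+n^{-\eps}\av V .
\]
Let $N_i$ be the event that (I1) holds and (I2) fails. It requires $\Re A_{ii}<0$ and $r_i\ge\Delta/2$. Given the other coordinates, it confines $|x_i|$ to an interval of relative length $Cn^{-\eps}$. So $\PP_x(N_i\mid\cF)\prec n^{-\eps}$. Since $p_0<1$ and $1-q<1/2$, H\"older's inequality and Lemma \ref{lem:weg} give
\[
\E_x[\one_{N_i}|\zeta|^{-p_0}\mid\cF]\prec n^{-c\eps}(1+r_i)^{q-1}.
\]
The contribution of $N_i$ to $\E_x\cE_{p_0}$ is therefore $\prec n^{-c\eps}\theta_i^{1-q}\PP_x(r_i\ge\Delta/2)\prec n^{-c\eps}V_i/n$. Here we used that $h(\varphi_i)\asymp\theta_i^{1-q}$ when $\Re A_{ii}<0$. For $p=1$ the same bound holds without the factor $n^{-c\eps}$. This proves \eqref{eq:step2}.

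\emph{Step 3: contraction.} In the sum in \eqref{eq:step1}, the range $x_i^2\le n^{-1/\beta}\log n$ contributes
\[
\prec\sum_i\big(n^{-1/\beta}|A_{ii}|\theta_i\big)^q\le C\big(n^{-1/\beta}/\eta\big)^{q-\beta}\av V\le n^{-c}\av V .
\]
On the remaining range we use \eqref{eq:scale}. Altogether, w.o.p.
\begin{equation}\label{eq:contr}
\E_xf(\zeta)\le(\nu\mu+o(1))\av V+n^{C\eps}\eta^q .
\end{equation}
Delete columns and rows alternately. Let $m_k$ be $\E\av V$ after $k$ deletions, for the type of the vertex to be deleted next. By exchangeability, $m_k$ equals $\E f(\zeta)$ times $1+o(1)$ for a column, and times $\sa+o(1)$ for a row. So \eqref{eq:contr} gives $m_k\le\Lambda'm_{k+2}+n^{C\eps}\eta^q$ with a constant $\Lambda'<1$. Since $m_k\le C/\eta$, after $O(\log n)$ iterations we obtain $\E\av V\le n^{C\eps}\eta^q$ for both types.

It remains to bound $\Yn^q=|\zeta|^{-q}\theta(\zeta)^q$. If $|\zeta|\ge n^{-2\eps}$, it is at most $Cn^{2\eps}f(\zeta)$. Otherwise, w.o.p.\ $x$ is not calm and no index is isolated, and then $\Yn^q\le|\zeta|^{-1}(\Im\zeta)^{1-q}\prec\cE_1$. By \eqref{eq:step2} and \eqref{eq:contr}, $\E\Yn^q\le n^{C\eps}\eta^q$. As $\eps$ is arbitrary, the proof is complete.
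\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: small coordinates]
If $\gamma s_*<1$, take $q=1/(2\gamma)$. Otherwise take $q$ slightly above $q_*$. In both cases $\eta=\rho^{1/(2q-1)}$ satisfies
\[
n^\gamma\eta=n^{(2q\gamma-1)/(2q-1)}\le n^{\sD(\gamma)+\kappa}.
\]
By \eqref{eq:loc}, w.o.p.\ the $\lambda_k$ with $k\le n^\gamma$ lie in a deterministic interval $[0,(1+o(1))E_\gamma]$. Divide it into at most $1/\eta$ intervals $J$ of length $\eta$, and let $I_J=\{j:\Pi(J)_{jj}\ge n^{-\kappa}\}$. Proposition \ref{prop:dens} gives $|I_J|\le n^\kappa\cN(J)\prec n^{\sD(\gamma)+2\kappa}$. By \eqref{eq:PiY} and Proposition \ref{prop:upper},
\[
\E\sum_J\sum_{\lambda_k\in J}\sum_{j\notin I_J}u_k(j)^2\le n^{-\kappa(1-q)}\sum_J\sum_j\E\,\Pi(J)_{jj}^q\prec n^{-\kappa(1-q)}\,n\,\eta^{2q-1}=n^{\gamma-\kappa(1-q)} .
\]
The coordinates in $I_J$ with $u_k(j)^2<n^{-\sD(\gamma)-3\kappa}$ carry mass $\prec n^{-\kappa}$. Hence
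\begin{equation}\label{eq:small}
\E\sum_{k\le n^\gamma}\sum_ju_k(j)^2\,\one\{u_k(j)^2<n^{-\sD(\gamma)-3\kappa}\}\le n^{\gamma-c}.
\end{equation}
If $\sD(\gamma)=0$, the theorem follows by Markov's inequality, since $\kappa$ is arbitrary.
\end{proof}

\section{Delocalization for $\gamma s_*>1$}\label{s:deloc}

In this section $\gamma s_*>1$. We fix
\[
\max(\beta,\tfrac12)<q<q_*,\qquad 0<\kappa<\frac{2\gamma-1}3,\qquad\eta=n^{-\gamma+\kappa},\qquad w=\rho^{1/(2q-1)} .
\]
By \eqref{eq:up} and Lemma \ref{lem:low}, $\Theta^\rr$ is the width of a resonance at a new column. We bound it from below.

\begin{proposition}\label{prop:width}
If $E/E_\gamma\to1$, then $\PP(\Theta^\rr\le n^{-\kappa}w)\le n^{-c}$ for some $c>0$ and all large $n$.
\end{proposition}

The difficulty is that one added vertex can change $\Theta$ drastically. We control $\Theta$ through the more stable quantity
\[
\Psi_y(X)=\sum_{\text{columns }j}(Y_j-1/y)_+ .
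\]
Deleting a vertex $k$ changes $\cG_{jj}$ by $\cG_{jk}^2/\cG_{kk}$. So \eqref{eq:ward} gives
\begin{equation}\label{eq:Psi}
|\Psi_y(X)-\Psi_y(X^{(k)})|\le2/\eta=2n^{\gamma-\kappa}.
\end{equation}

\begin{lemma}\label{lem:inc}
Let $0<\eps<\kappa$ and $\eta\le y\le\rho$. W.o.p., if $\Psi_y\ge n^{\gamma-\eps}$, then $\Theta^\rr\le n^{4\eps}y$ and $\Theta^\rc\le n^{5\eps}y$.
\end{lemma}

\begin{proof}
Let $v=e_i-(\cG_{ki}/\cG_{kk})e_k$. Then $v^*\cG v$ is the $i$-th diagonal entry of the resolvent of $X^{(k)}$, read as $0$ if $i=k$. The triangle inequality for the form $\Im\cG$ gives
\[
\big|Y_i(X^{(k)})^{1/2}-Y_i^{1/2}\big|^2\le|\cG_{ik}|^2\,Y_k/|\cG_{kk}|^2 .
\]
Let $\pi$ be a probability measure on the vertices such that
\begin{equation}\label{eq:pi}
\max_k\ \pi_kY_k/|\cG_{kk}|^2=o(\eta).
\end{equation}
By \eqref{eq:ward}, $\sum_k\pi_k|Y_i(X^{(k)})^\beta-Y_i^\beta|=o(Y_i^\beta)$ uniformly in $i$. Thus, with $\pi$-probability $1-o(1)$, deleting $k$ changes $\Theta^\rr$ and $\Theta^\rc$ by a factor $1+o(1)$.

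For fixed $m\ge0$, let $\mathcal A_m$ be the set of matrices with $\Psi_y\ge2^{-m}n^{\gamma-\eps}$ and $\Theta^\rr\ge2^{-m}n^{4\eps}y$. For $X\in\mathcal A_m$, the measure $\pi_k=(Y_k-1/y)_+/\Psi_y$ on the columns satisfies \eqref{eq:pi}, because $Y_k\le|\cG_{kk}|$ and $1/\Psi_y=o(\eta)$. With \eqref{eq:Psi}, this gives
\[
\one\{X\in\mathcal A_m\}\le C_m\,n^{\eps-\gamma}\sum_k(Y_k-1/y)_+\,\one\{X^{(k)}\in\mathcal A_{m+1}\}.
\]
Take expectations, and apply \eqref{eq:up} to column $k$. For every $D$ we get
\[
\PP(X\in\mathcal A_m)\le n^{-\eps/4}\,\PP(X^{(1)}\in\mathcal A_{m+1})+O(n^{-D}).
\]
Iterating any fixed number of times shows that w.o.p.\ $X\notin\mathcal A_0$. This is the bound on $\Theta^\rr$.

Now put $t=n^{4\eps}y$. As $\Theta^\rc\prec\rho$, we may assume $t\le1$. Let $\mathcal B_m$ be the set of matrices with $\Theta^\rr\le2^mt$ and $\Theta^\rc\ge2^{-m}n^\eps t$. Since $d_k^\rr\le1$, Lemmas \ref{lem:Q} and \ref{lem:reg} show that w.o.p.\ at least $cn$ rows have $|A_{kk}|\ge c$. If $X\in\mathcal B_m$, half of them have $Y_k/|A_{kk}|^2\le C_mt$, and the uniform measure on this half satisfies \eqref{eq:pi}. When row $k$ is regarded as new, $Y_k/|A_{kk}|^2=\Im\zeta$. By Lemma \ref{lem:weg}, $\PP_x(\Im\zeta\le C_mt)\prec n^{-\eps/3}$ if $X^{(k)}\in\mathcal B_{m+1}$. So the same recursion holds for $\mathcal B_m$, with a row deleted at each step. Hence w.o.p.\ $X\notin\mathcal B_0$.
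\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:width}]
Suppose that the probability is $n^{-o(1)}$ along a subsequence. Recall that $\Theta^\rr\succ\eta$. By pigeonholing, there is a deterministic $y_0\in[n^{-o(1)}\eta,n^{-\kappa}w]$ such that $\mathcal D=\{y_0\le\Theta^\rr\le2y_0\}$ has probability $n^{-o(1)}$. Let $\eps$ be small, depending on $\kappa$, $q$ and $\gamma$, and put
\[
y=n^\eps y_0,\qquad y_1=n^{8\eps}y_0 .
\]
By \eqref{eq:Lam} there is $\nu<\nu_q$ with $\sa\mu_{\rm row}\mu_{\rm col}\nu^2>1$. Choose $\tau$ by Lemma \ref{lem:T}(ii).

Let $X_0$ be $X$ with a new column. Obtain $X_1,X_2,\dots$ from it by adding a row, then a column, and so on. Put
\[
\chi_k=\one\big\{\Psi_y(X_k)\ge2n^{\gamma-\eps}-2(k+1)/\eta\big\},\qquad m_k=\E\big[\chi_k\av{V_i\one\{\theta_i\ge y_1\}}\big].
\]
Here $V_i$ and $\theta_i$ refer to $X_k$ and to the type of the vertex added last. Each $\chi_k$ is invariant under permutations of the rows and of the columns, and $\chi_k\le\chi_{k+1}$ by \eqref{eq:Psi}. For $k=O(\log n)$, Lemma \ref{lem:inc} shows that w.o.p.
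\begin{equation}\label{eq:chi}
\chi_k=1\quad\Longrightarrow\quad\Theta^\rr(X_k),\ \Theta^\rc(X_k)\le n^{-2\eps}y_1 .
\end{equation}

\emph{Step 1: the initial value.} By Lemma \ref{lem:low}, $\E[(\Yn-1/y)_+;\mathcal D]\ge\rho n^{-o(1)}$. By exchangeability, the event $\{\Psi_y(X_0)<3n^{\gamma-\eps}\}$ contributes at most $C\rho n^{-\eps}$ to this expectation. Outside that event, $\Psi_y(X)\ge2n^{\gamma-\eps}$. On the other hand, $\E_x(\Yn-1/y)_+\prec\rho$ by \eqref{eq:up}. It follows that
\[
\mathcal D'=\mathcal D\cap\{\Psi_y(X)\ge2n^{\gamma-\eps}\}
\]
has probability $n^{-o(1)}$. This event depends only on $X$, and it implies $\chi_0=1$.

On $\mathcal D'$, apply Lemma \ref{lem:low} with $t=n^{-10\eps}$. On the event in that lemma we have $\Re\zeta\le0$, $|\zeta|\le2t$ and $\theta(\zeta)\ge y_1$, so $f(\zeta)\ge cy_1^{1-q}$. For small $\eps$ we conclude that
\begin{equation}\label{eq:seed}
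m_0\ge n^{-11\eps}\rho\,y_1^{1-q}=n^{-11\eps}(w/y_1)^{2q-1}y_1^q\ge n^{c}y_1^q .
\end{equation}

\emph{Step 2: expansion.} Let $\chi_k=1$, and let $x$ be the vertex added to $X_k$. Fix a small $\delta>0$, and let $\mathcal K_\delta$ be as in Lemma \ref{lem:T}. For each $i$ with $\theta_i\ge y_1$, let $O_i$ be the event that (I1) holds and
\[
\delta\le S^{(i)}\le1/\delta,\qquad T^{(i)}\le n^{-\eps}y_1,\qquad|\zeta_i|/S^{(i)}\in\mathcal K_\delta .
\]
On $O_i$ we have $\Im\zeta_i\ge\delta^2y_1$, so these events are disjoint. Conditions (I1) and $T^{(i)}\le n^{-\eps}y_1$ do not involve $x_i$. They hold with probability $1-o(1)$, by \eqref{eq:Fi}, \eqref{eq:tail} and \eqref{eq:chi}. On $O_i$ we also have $x_i^2\ge\delta^2\eta/2$, where the density asymptotics apply. So \eqref{eq:scale} gives
\[
\E_x[f(\sigma_i);O_i]\ge(\nu\mu-\delta')V_i/n,
\]
where $\delta'\to0$ as $\delta\to0$.

On $O_i$ the index $i$ is isolated, so w.o.p.\ $\zeta=(1+o(1))\sigma_i$. Since $\Im\zeta^{(i)}\prec n^{-\eps}y_1$, the triangle inequality for the form $\Im A$ also gives $\Im\zeta=(1+o(1))\Im\sigma_i$. Therefore $\theta(\zeta)=(1+o(1))\theta(\sigma_i)$ and $f(\zeta)=(1+o(1))f(\sigma_i)$.

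If $\Re\sigma_i\le0$, then $|\sigma_i|^2\le|\zeta_i|^2-(S^{(i)})^2\le(1-\delta^2)|\zeta_i|^2$, and hence $\theta(\zeta)\ge\theta_i\ge y_1$. If $\Re\sigma_i>0$ and $\theta(\zeta)<y_1$, then $f(\sigma_i)\le Cy_1^q$. Summing over the disjoint events $O_i$, we get
\[
\E_x[f(\zeta);\theta(\zeta)\ge y_1]\ge(\nu\mu-2\delta')\av{V_i\one\{\theta_i\ge y_1\}}-Cy_1^q .
\]
Multiply by $\chi_k\le\chi_{k+1}$, take expectations, and use exchangeability. For small $\delta$, this yields $m_{k+2}\ge\Lambda'm_k-Cy_1^q$ with a constant $\Lambda'>1$. By \eqref{eq:seed}, $m_{2k}\ge\Lambda'^km_0/2\ge\Lambda'^k/n$. But $m_k\le C/\eta\le Cn$. This is a contradiction when $k$ is a large multiple of $\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: large coordinates]
Let $y=n^{-2\kappa}w$. Let $E^+=(1+o(1))E_\gamma$ be a deterministic upper bound for $\lambda_{\lceil n^\gamma\rceil}$, valid w.o.p. We claim that, for each column $j$,
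\begin{equation}\label{eq:final}
\sup_{0\le E\le E^+}\E[Y_j;Y_j\ge1/y]\le\rho n^{-c}.
\end{equation}
Otherwise there are energies $E=E(n)$ at which the expectation is at least $\rho n^{-o(1)}$, along a subsequence. We may assume that $E/E_\gamma$ converges. If the limit is $1$, then \eqref{eq:up} shows that the expectation is $\prec\rho\,(n^{-\kappa/3}+\PP(\Theta^\rr\le n^{-\kappa}w))$, and Proposition \ref{prop:width} gives a contradiction. If the limit is smaller, then $E\le E_{\gamma'}$ for some $\gamma'\in(\gamma-\kappa,\gamma)$. Our choice of $\kappa$ ensures $\gamma'>1/2$ and $n^{-\gamma'}\le\eta\le n^{\gamma'-1}$. So \eqref{eq:up}, with $\gamma'$ in place of $\gamma$, shows that the expectation is $\prec n^{\gamma'-1}$. This is again a contradiction.

Cover $[0,E^+]$ by at most $1/\eta$ intervals of length $\eta$. By \eqref{eq:PiY} and \eqref{eq:final},
\[
\E\sum_{k\le n^\gamma}\sum_ju_k(j)^2\,\one\{u_k(j)^2\ge C\eta/y\}\le Cn\rho\,n^{-c}=Cn^{\gamma-c}.
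\]
Here $\eta/y=n^{3\kappa-(2q\gamma-1)/(2q-1)}$. So $C\eta/y\le n^{-\sD(\gamma)+4\kappa}$ when $q$ is close to $q_*$. Combine this with \eqref{eq:small} and Markov's inequality. Since $\kappa$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Technical lemmas}\label{s:tech}

Recall that $\mathsf S$ is the positive stable variable with $\E e^{-t\mathsf S}=e^{-t^\beta}$.

\begin{lemma}\label{lem:sum}
Let $0\le a_i\le n^{o(1)}$ be deterministic, with $\Gamma(1-\beta)\av{a^\beta}\to b\in(0,\infty)$, and let $\Sigma=\sum a_ix_i^2$. Then $\Sigma$ converges in law to $b^{1/\beta}\mathsf S$, and $\PP(\Sigma\le t)\le\exp(-ct^{-\beta/(1-\beta)})$ for $t\ge\ee$. If $b=\bb$ and $E/E_\gamma\to1$, then $\PP(\Sigma\le E)=n^{\gamma-1+o(1)}$.
\end{lemma}

\begin{proof}
Since $\PP(\xi^2>t)\sim t^{-\beta}$, we have $-\log\E e^{-sx_i^2}=(\Gamma(1-\beta)+o(1))s^\beta/n$ uniformly for $0\le s\le n$. So $-\log\E e^{-s\Sigma}=(b+o(1))s^\beta$ uniformly for $s\le\sqrt n$. This gives the convergence and, by the Chernoff bound, the tail estimate. It also gives
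\[
\frac1{\log n}\log\E\exp\big(-s(\log n)\Sigma/\ee\big)\to-bs^\beta\qquad(s>0).
\]
The limit is smooth and strictly convex, and its derivative takes every negative value. The Chernoff bound and exponential tilting, as in the G\"artner--Ellis theorem, yield $\PP(\Sigma\le(y+o(1))\ee)=n^{-I(y)+o(1)}$, where
\[
I(y)=\sup_{s>0}(bs^\beta-sy)=(1-\beta)\,b^{1/(1-\beta)}(\beta/y)^{\beta/(1-\beta)} .
\]
For $b=\bb$, \eqref{eq:Eg} says that $I(E_\gamma/\ee)=1-\gamma$.
\end{proof}

\begin{lemma}\label{lem:mom}
Let $k$ range over the rows, or over the columns. Let $Z,Z_k\ge0$ be polynomially bounded functions of the matrix, and let $z_0\ge1$ be deterministic. Suppose that, for all admissible dimensions,
\[
Z\prec z_0+\sum_kZ_k,\qquad Z(X)\prec z_0+Z(X^{(k)}),\qquad\E[Z_k\mid X^{(k)}]\prec z_0/n .
\]
Then $Z\prec z_0$.
\end{lemma}

\begin{proof}
For an integer $p\ge1$, the first two hypotheses give
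\[
\E Z^p\prec z_0\,\E(z_0+Z)^{p-1}+\sum_k\E\big[Z_k\,(z_0+Z(X^{(k)}))^{p-1}\big].
\]
Condition on $X^{(k)}$ and use induction on $p$ to get $\E Z^p\prec z_0^p$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:T}
Let $\max(\beta,\frac12)<q<1$, and recall \eqref{eq:h} and \eqref{eq:R}. Put $\mathcal K_\delta=\{t\in[\delta,1/\delta]:|t-1|\ge\delta\}$.

(i) If $\nu>\nu_q$, there is $\tau$ such that $R(\varphi,(0,\infty))\le\nu$ for all $\varphi\in(0,\pi)$.

(ii) If $\nu<\nu_q$, there is $\tau$ such that $R(\varphi,\mathcal K_\delta)\ge\nu$ for all small $\delta$ and all $\varphi\in(0,\pi)$.
\end{lemma}

\begin{proof}
We have $\theta(1+te^{\ii\varphi})=t\sin\varphi/|1+te^{\ii\varphi}|$. So, for fixed $\tau$ and uniformly in $\varphi$, the ratio $f(1+te^{\ii\varphi})/h(\varphi)$ is at most $Ct^q$ for $t\le1/2$, and at most $Ct^{1-q}|1-t|^{q-\beta-1}$ for $t>1/2$. This majorant is integrable against $t^{-1-\beta}dt$. Hence $R(\varphi)=R(\varphi,(0,\infty))$ is continuous, and $R(\varphi,\mathcal K_\delta)\to R(\varphi)$ uniformly as $\delta\to0$. Dominated convergence gives
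\[
R(0+)=\beta\int_0^\infty t^{q-\beta-1}(1+t)^{-q-\beta}dt=\nu_q,\qquad R(\pi-)=\beta\int_1^\infty(t-1)^{q-\beta-1}t^{-q-\beta}dt=\nu_q .
\]
In the second limit, the range $t<1$ does not contribute because $q>1-q$.

Since $\arg(1+te^{\ii\varphi})<\varphi$, the function $R(\varphi)$ is decreasing in $\tau$. It tends to $0$ as $\tau\to\infty$ and to $\infty$ as $\tau\to-\infty$. By Dini's theorem, both limits are uniform on compact subsets of $(0,\pi)$. For $\tau=0$, the required inequality holds with a margin near both endpoints. It persists there, and holds everywhere else, once $\tau$ is large and positive in case (i), or large and negative in case (ii).
\end{proof}

\end{document}
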